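\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of Gibbs measures]{Rigidity of Gibbs Measures under Codes of Finite Expected Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the area preserving Anosov diffeomorphisms of the two-torus, equipped with Gibbs measures of smooth or geometric potentials, up to isomorphism with finite expected coding time. Measures of maximal entropy are known to be classified by their entropy. We show that for every other measure of this class the isomorphism coincides almost everywhere with a $C^\infty$ conjugacy. We also prove that such isomorphisms between the non-Haar smooth Gibbs measures of an irreducible hyperbolic automorphism of a torus of any dimension are affine. As applications, we show that the Parry--Schmidt invariants are not complete for Gibbs measures, and that a measurable conjugacy of any positive Sobolev regularity between nonlinear area preserving Anosov diffeomorphisms of the two-torus is smooth.
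\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a measure theoretic isomorphism between two stationary processes with finite alphabets. Its \emph{coding time} at $x$ is the least $R$ for which the symbols $x_{-R},\dots,x_R$ determine the zeroth symbol of $\pi x$. Markov partitions carry this notion over to Anosov diffeomorphisms with Gibbs measures. These systems are Bernoulli \cite{Bow75}, so entropy classifies them up to isomorphism. Parry \cite{Par79} discovered that entropy no longer suffices if the coding time is required to have finite expectation. This opened the problem of classifying systems under the finer relation.

Most work on the problem concerns Markov chains. Krieger \cite{Kri83}, Parry and Schmidt \cite{PS84} and Schmidt \cite{Sch84} obtained three invariants: the $\beta$-function, the group $\Delta$ and the coset $c\Delta$. All three are computed from the periods and weights of periodic orbits, and they were conjectured to be complete for mixing Markov chains (see \cite{Boy08}). For measures of maximal entropy, the codes of Adler and Weiss \cite{AW70} and of Adler and Marcus \cite{AM79} show that entropy is the only invariant. Codes that carry potentials of infinite range are studied in \cite{BBG07}. As far as we know, the classification has remained open for the most basic non-Markov examples, the nonlinear Anosov diffeomorphisms of the two-torus with their invariant area.

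In this paper we solve the problem for these maps, and more generally for their Gibbs measures with smooth or geometric potentials. The answer is opposite to the Markov one. Apart from the measures of maximal entropy, \emph{every} isomorphism with finite expected coding time is a $C^\infty$ conjugacy. We only use a weak consequence of the hypothesis, namely that the isomorphism sends almost every homoclinic pair to a homoclinic pair, and we assume nothing about its inverse.

Earlier smoothness theorems for Anosov diffeomorphisms start from a \emph{continuous} conjugacy. This is the case for the theorem of de la Llave, Marco and Moriy\'on \cite{Lla87,MM87,Lla92} and for that of Gogolev and Rodriguez Hertz \cite{GRH}, which applies to suspensions. Our task is to produce the continuity. Rigidity of measurable conjugacies was known for expanding circle maps \cite{SS85} and for horocycle flows \cite{FO87}, but these systems are far from being invertible Bernoulli systems.

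The proof has two parts. First, as in \cite{Kri83}, the isomorphism preserves the Radon--Nikodym cocycle of the homoclinic relation. This gives continuous functions on the two tori that match on sets of positive measure. Comparing such functions is in the spirit of the matching functions of \cite{GRH}. Second, the increments of these functions over very short unstable segments are asymptotically linear. The slope is a Birkhoff sum of a version of the Anosov cocycle of Hurder and Katok \cite{HK90} and of the longitudinal cocycle of Foulon and Hasselblatt \cite{FH03}. This sum diverges in probability, so it dominates all error terms and forces the isomorphism to be affine along leaves.

The paper is organized in the following way. Section 2 sets up the homoclinic cocycles. In Section 3 we compute their increments for area preserving maps, and in Section 4 we prove our main result, Theorem~\ref{main}. Section 5 treats Gibbs measures of toral automorphisms in all dimensions (Theorem~\ref{linear}).

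Sections 6 and 7 contain the applications. In the first we give the classification (Theorem~\ref{classification}) and exhibit two Gibbs measures with identical periodic weights that are not equivalent (Corollary~\ref{reversal}). In the second we prove automatic smoothness of Sobolev conjugacies (Theorem~\ref{sobolev}). We do not treat dissipative diffeomorphisms or nonlinear ones in higher dimension, and our results say nothing about the conjecture for Markov chains.

\section{Isomorphisms preserving homoclinic pairs}

Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\T^d$. There are a hyperbolic automorphism $A$ and a bi-H\"older homeomorphism $h$ with $hf=Ah$ (see \cite{Man74,KH95}). Write $k=k^u+k^s$ for the splitting of $k\in\Z^d$ into its unstable and stable parts for $A$, and put
$$
T_kx:=h^{-1}(hx+k^u).
$$
Since $k^u=-k^s$ modulo $\Z^d$, this is a free action of $\Z^d$ whose orbits are the sets $W^s(x)\cap W^u(x)$. Two points of one orbit are called \emph{homoclinic}. The vectors $k^u$ are dense in $\T^d$, and
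\begin{equation}\label{small}
fT_k=T_{Ak}f,\qquad \sup_x d(T_{A^nk}x,x)\le C_k\theta^{|n|}\quad(n\in\Z).
\end{equation}
Here and below $\theta\in(0,1)$ and $C$ denote constants whose values may change.

Let $\varphi$ be a H\"older function and $\mu$ its equilibrium measure. It has full support and is mixing \cite{Bow75}. Define the continuous functions
$$
r(k,x):=\sum_{n\in\Z}\bigl(\varphi(f^nT_kx)-\varphi(f^nx)\bigr).
$$
They satisfy $r(k+l,x)=r(l,x)+r(k,T_lx)$ and $r(Ak,fx)=r(k,x)$. We use the following form of the equivalence of Gibbs and equilibrium states.

\begin{prop}[\cite{HR92}]\label{gibbs}
The measure $\mu$ is the only Borel probability measure such that $\mu(T_kE)=\int_Ee^{r(k,x)}d\mu$ for all $k\in\Z^d$ and all Borel sets $E$. In particular, it is ergodic for the action $T$.
\end{prop}

\begin{lem}\label{constant}
The following are equivalent: $\mu$ is the measure of maximal entropy; $r\equiv0$; each function $r(k,\cdot)$ is constant.
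\end{lem}
\begin{proof}
If each $r(k,\cdot)$ is constant, then $r$ is a homomorphism $\Z^d\to\R$. It vanishes on the finite index subgroup $(A-I)\Z^d$, so $r\equiv0$. By Proposition~\ref{gibbs}, $r\equiv 0$ if and only if $h_*\mu$ is invariant under the dense group of translations by the vectors $k^u$. This means that $h_*\mu$ is the Haar measure, which is the measure of maximal entropy of $A$.
\end{proof}

Convergence in probability will refer to $\mu$ unless another measure is named.

\begin{lem}\label{lusin}
If $U$ is a measurable real function and $k\in\Z^d$, then $U\circ T_{A^nk}-U\to0$ in probability as $|n|\to\infty$.
\end{lem}
\begin{proof}
We have $r(A^nk,x)=r(k,f^{-n}x)$. Hence the maps $T_{A^nk}^{\pm1}$ have Radon--Nikodym derivatives bounded uniformly in $n$. They converge uniformly to the identity by \eqref{small}, so the claim follows from Lusin's theorem.
\end{proof}

Consider now a second system $(g,\nu)$ of the same kind on $\T^d$. We denote its linear part by $B$ and its other data by $h'$, $T'$, $r'$ and so on. Let $\pi$ be an \emph{isomorphism}, that is, a measurable bijection between sets of full measure with $\pi f=g\pi$ and $\pi_*\mu=\nu$. We impose one condition on it:
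\begin{enumerate}
\medskip
\item[{\bf (H)}] for every $k\in\Z^d$ and $\mu$-almost every $x$, the points $\pi(T_kx)$ and $\pi(x)$ are homoclinic.
\medskip
\end{enumerate}
Condition (H) defines measurable functions $c(k,\cdot)$ with values in $\Z^d$ by
$$
\pi(T_kx)=T'_{c(k,x)}\pi(x).
$$
Almost everywhere $c(k,x)\ne0$ for $k\ne0$, and
\begin{equation}\label{cocycle}
c(k+l,x)=c(l,x)+c(k,T_lx),\qquad c(Ak,fx)=Bc(k,x).
\end{equation}
The quantities that we shall compare are the increments
$$
\Delta_N(x;k,l):=r(k,T_{A^{-N}l}x)-r(k,x),\qquad N\ge1.
$$

\begin{lem}\label{match}
Assume Condition (H) and let $k,l\in\Z^d$. Then
\begin{enumerate}
\item $r(k,x)=r'(c(k,x),\pi x)$ almost everywhere;
\item on a set of points $x$ whose measure tends to $1$ as $N\to\infty$,
$$
\Delta_N(x;k,l)=\Delta'_N\bigl(\pi x;\,c(k,x),\,c(l,f^Nx)\bigr).
$$
\end{enumerate}
\end{lem}
\begin{proof}
If $c(k,\cdot)=k'$ on a set $E$, then $\mu(T_kE)=\nu(T'_{k'}\pi E)$. By Proposition~\ref{gibbs} this reads $\int_Ee^{r(k,x)}d\mu=\int_Ee^{r'(k',\pi x)}d\mu$, which gives (1).

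Put $z=T_{A^{-N}l}x$. By \eqref{cocycle}, $\pi z=T'_{B^{-N}c(l,f^Nx)}\pi x$. By Lemma~\ref{lusin}, $c(k,z)=c(k,x)$ with probability tending to $1$. Applying (1) at $x$ and at $z$ gives (2).
\end{proof}

The distributions of $c(k,x)$ and $c(l,f^Nx)$ do not depend on $N$. Hence an error term that tends to zero in probability, or is bounded in probability, for each fixed pair of indices keeps this property when these random indices are substituted. We shall use this without further comment.

\begin{prop}\label{conj}
Assume Condition (H), and suppose that each $c(k,\cdot)$ is constant almost everywhere. Then $\pi$ coincides almost everywhere with a topological conjugacy $x\mapsto h'^{-1}(Lhx+v)$, where $L\in GL(d,\Z)$ and $v\in\T^d$.
\end{prop}
\begin{proof}
We use $h$ and $h'$ to identify $f$ with $A$ and $g$ with $B$. By \eqref{cocycle}, $c(k,\cdot)=Lk$ for an injective homomorphism $L$ of $\Z^d$ with $LA=BL$. Then $L(k^u)=(Lk)^u$, so the map $x\mapsto\pi x-Lx$ is $T$-invariant. By ergodicity it equals a constant $v$.

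By Lemma~\ref{match}(1) and continuity, $r(k,x)=r'(Lk,Lx+v)$ for all $x$. Let $w\in\T^d$ satisfy $Lw=0$. Translation by $w$ commutes with $T$ and preserves $r$, so it preserves $\mu$ by Proposition~\ref{gibbs}. As $\pi$ is injective on a set of full measure, $w=0$. Thus $L$ is invertible. The relation $\pi f=g\pi$ extends to all points because $\mu$ has full support.
\end{proof}

\section{Increments for area preserving maps}

From now until the end of Section 4 we take $d=2$. Let $J^u$ and $J^s$ be the norms of $Df$ on the unstable and stable directions in the flat metric. We call $(f,\mu)$ \emph{admissible} if
\begin{enumerate}
\medskip
\item[{\bf (A1)}] $f$ is a $C^\infty$ Anosov diffeomorphism of $\T^2$ that preserves a smooth positive area;
\item[{\bf (A2)}] $\mu$ is the equilibrium measure of $\varphi=\varphi_0-t\log J^u$ for some $\varphi_0\in C^\infty(\T^2)$ and $t\in\R$.
\medskip
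\end{enumerate}
The normalized area corresponds to $\varphi_0=0$ and $t=1$. If $(f,\mu)$ is admissible, then so is $(f^2,\mu)$. So is $(f^{-1},\mu)$, because $\log J^u+\log J^s$ is a coboundary.

In this section we assume that $f$ preserves the orientations of both invariant foliations. It then preserves an area form $\Omega$ of total mass one. Let $X^u$ and $X^s$ be the positive unit vector fields along the foliations. They are of class $C^{1+\gamma}$ for some $\gamma>0$ (see \cite{HK90,Has94}). In particular $\varphi$ is Lipschitz.

For $z\in W^u(y)$ define the \emph{affine coordinate}
$$
u_y(z):=\int_y^z\prod_{n\ge1}\frac{J^u(f^{-n}y)}{J^u(f^{-n}w)}\,dw,
$$
where $dw$ is signed arc length on $W^u(y)$. Put $u(l,y):=u_y(T_ly)$. For $l\neq0$ this is a continuous function of $y$ without zeros. A change of variables gives
\begin{equation}\label{equiv}
u_{fy}(fz)=J^u(y)\,u_y(z).
\end{equation}
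The values $|u_y(z)|$ are uniformly bounded below when the images under $h$ of $y$ and $z$ are at distance at least $1$ along the leaf. Hence \eqref{equiv} shows that $u_y$ is a homeomorphism onto $\R$, and that $|u(l,y)|\to\infty$ uniformly in $y$ as $|l^u|\to\infty$. The same construction for $f^{-1}$ gives the stable affine coordinate $s(k,y)$ of $T_ky$ relative to $y$.

\begin{prop}\label{asym}
Suppose that $\mu$ is not the measure of maximal entropy, and let $k,l\ne0$. Then, with probability tending to $1$,
$$
\Delta_N(x;k,l)=\Gamma_N(x;k)\,u(l,f^Nx)\,\bigl(1+\varepsilon_N(x;k,l)\bigr),
$$
where $\Gamma_N(x;k)\neq0$ does not depend on $l$, and $\varepsilon_N\to0$ in probability.
\end{prop}

The proof needs two lemmas, for which we lift $f$ and $h$ to $\R^2$. A \emph{rectangle} $Q$ is the preimage under $h$ of a parallelogram with sides parallel to the eigenvectors of $A$. We label its vertices $x$, $x^u\in W^u(x)$, $x^s\in W^s(x)$ and $x^{us}$, and orient its boundary in the order $x,x^u,x^{us},x^s$. Set
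$$
|Q|:=\int_Q\Omega,\qquad D(Q):=\varphi(x^{us})-\varphi(x^u)-\varphi(x^s)+\varphi(x).
$$
Thus $|Q|$ is a signed area.

\begin{lem}\label{mixed}
There is a H\"older function $\omega$ on $\T^2$ such that $D(Q)=\int_Q\omega\,\Omega$ for every rectangle $Q$.
\end{lem}
\begin{proof}
We first show that the signed curvature $\kappa$ of the unstable leaves is $C^{1+\gamma'}$ for some $\gamma'>0$. It is bounded and satisfies $\kappa\circ f=a\kappa+b$, where
$$
a=\frac{\det Df}{(J^u)^3},\qquad b=\frac{\det\bigl(DfX^u,D^2f(X^u,X^u)\bigr)}{(J^u)^3}
$$
are $C^{1+\gamma}$. Therefore $\kappa=\sum_{n\ge1}\kappa_n$ with $\kappa_n=(b\circ f^{-n})\prod_{j=1}^{n-1}a\circ f^{-j}$.

Let $\Lambda_n=\|Df^{-n}(x)\|$. By (A1), $\det Df^n$ is bounded above and below, and $\prod_{j=1}^nJ^u(f^{-j}x)$ is comparable to $\Lambda_n$. So the product in $\kappa_n(x)$ is at most $C\Lambda_n^{-3}$. Since $\sum_{j\le n}\Lambda_j\le C\Lambda_n$, we obtain
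$$
|\kappa_n(x)|+|d\kappa_n(x)|\le C\Lambda_n^{-2}\le C\theta^n.
$$
The $C^{1+\gamma}$ norms of the $\kappa_n$ grow at most exponentially. By interpolation the series converges in $C^{1+\gamma'}$ for small $\gamma'$.

The derivative $X^u\varphi$ is a smooth function of $x$, $X^u(x)$ and $\kappa(x)$. Hence the one-form $\eta$ defined by $\eta(X^u)=X^u\varphi$ and $\eta(X^s)=0$ is $C^{1+\gamma'}$. Its integral over $\partial Q$ equals $-D(Q)$. By Stokes' theorem we may take $\omega\,\Omega=-d\eta$.
\end{proof}

Let $Q$ have its corner at $x$, and let its stable side be the segment from $x$ to $T_kx$ that corresponds to the vector $-k^s$. By the definition of $r$ and the invariance of $\Omega$,
\begin{equation}\label{sum}
r(k,x^u)-r(k,x)=\sum_{n\in\Z}D(f^nQ)=\sum_{n\in\Z}\int_Q\omega\circ f^n\,\Omega .
\end{equation}
Write $S_N\omega=\sum_{n=0}^{N-1}\omega\circ f^n$.

\begin{lem}\label{diverge}
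If $\mu$ is not the measure of maximal entropy, then $|S_N\omega|\to\infty$ in probability.
\end{lem}
\begin{proof}
Suppose that $\omega=c_0+w\circ f-w$ with $c_0$ constant and $w$ continuous. The area is mixing, so $\int_Qw\circ f^n\,\Omega\to|Q|\int w\,\Omega$ as $n\to\pm\infty$. Since the series \eqref{sum} converges, $c_0=0$. Its partial sums then telescope and tend to $0$. Hence each $r(k,\cdot)$ is constant along unstable leaves. These are dense, so $r(k,\cdot)$ is constant, contrary to Lemma~\ref{constant}.

Thus $\omega$ is not cohomologous to a constant. By the Central Limit Theorem for Gibbs measures and the Liv\v{s}ic theorem (see \cite{Bow75,PP90}), $(S_N\omega-N\int\omega\,d\mu)/\sqrt N$ converges in distribution to a nondegenerate normal law. This implies the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{asym}]
Let $Q$ be the rectangle in \eqref{sum} with $x^u=T_{A^{-N}l}x$. Then \eqref{sum} computes $\Delta_N(x;k,l)$. Constants below depend on $k$ and $l$, but not on $x$ or $N$.

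The flow of $X^s$ is $C^1$. Using it to sweep out $Q$ from its unstable side, we find
\begin{equation}\label{area}
|Q|=\int_x^{x^u}b_k(z)\,dz,
\end{equation}
where $b_k$ is a continuous function on $\T^2$ without zeros. The same argument applies to the opposite side. So both unstable sides of $Q$ have length comparable to the area of $Q$. The unstable side of $f^NQ$ joins $y=f^Nx$ to $T_ly$. By the symmetric argument, both stable sides of $f^NQ$ also have length comparable to the area of $Q$.

As $\varphi$ is Lipschitz, $|D(f^nQ)|$ is at most $C$ times the total length of either pair of opposite sides of $f^nQ$. The unstable sides contract exponentially for $n<0$, and the stable sides for $n\ge N$. Therefore these terms contribute $O(|Q|)$ to \eqref{sum}.

For $0\le n<N$ the diameter of $f^nQ$ is at most $C(\theta^n+\theta^{N-n})$. Since $\omega$ is H\"older, $S_N\omega$ varies by at most $C$ on $Q$. Altogether,
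$$
\Delta_N(x;k,l)=|Q|\,\bigl(S_N\omega(x)+O(1)\bigr).
$$

Let $\ell_N$ be the signed length of the side from $x$ to $x^u$, and let $J_N(x)=\prod_{n=0}^{N-1}J^u(f^nx)$. Then
$$
J_N(x)\,\ell_N=\int_y^{T_ly}\prod_{n=1}^N\frac{J^u(f^{-n}y)}{J^u(f^{-n}w)}\,dw=u(l,y)\,(1+o(1)).
$$
By \eqref{area}, $|Q|=b_k(x)\ell_N(1+o(1))$. Both estimates are uniform in $x$. We put $\Gamma_N(x;k)=b_k(x)S_N\omega(x)/J_N(x)$ and conclude by Lemma~\ref{diverge}.
\end{proof}

\section{Rigidity on the two-torus}

We now state the main result.

\begin{thm}\label{main}
Let $(f,\mu)$ and $(g,\nu)$ be admissible, and suppose that $\mu$ is not the measure of maximal entropy of $f$. Then every isomorphism $\pi$ from $(f,\mu)$ to $(g,\nu)$ that satisfies Condition (H) coincides almost everywhere with a $C^\infty$ diffeomorphism conjugating $f$ to $g$.
\end{thm}

\begin{proof}
Passing to $f^2$ and $g^2$ does not affect Condition (H), and a smooth version of $\pi$ conjugates $f$ to $g$ because $\mu$ has full support. So we may assume that both maps preserve the orientations of their foliations. By Lemmas~\ref{constant} and \ref{match}(1), $\nu$ is not the measure of maximal entropy either.

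Lemma~\ref{const-c} below shows that each $c(k,\cdot)$ is constant. By Proposition~\ref{conj} we may therefore take $\pi$ to be a topological conjugacy. The function $\sigma^u$ of Lemma~\ref{affine} then has a continuous version without zeros, so \eqref{slope} holds at every point. Multiplying it along a periodic orbit shows that corresponding periodic points have equal unstable eigenvalues. The stable eigenvalues are their reciprocals.

By the theorem of de la Llave, Marco and Moriy\'on \cite{Lla87,MM87,Lla92}, a topological conjugacy between $C^\infty$ Anosov diffeomorphisms of $\T^2$ that preserves the eigenvalues of all periodic orbits is a $C^\infty$ diffeomorphism. This completes the proof.
\end{proof}

It remains to prove the two lemmas. We keep the assumptions just made.

\begin{lem}\label{affine}
There are measurable functions $\sigma^u$ and $\sigma^s$ without zeros such that for almost every $y$ and all $l\in\Z^2$,
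$$
u'(c(l,y),\pi y)=\sigma^u(y)\,u(l,y),\qquad s'(c(l,y),\pi y)=\sigma^s(y)\,s(l,y).
$$
For $*=u,s$ they satisfy
\begin{equation}\label{slope}
\sigma^*(fy)\,J^*_f(y)=J^*_g(\pi y)\,\sigma^*(y).
\end{equation}
\end{lem}
\begin{proof}
Fix $k\ne0$. For $l\ne0$ put $\rho_l(y)=u'(c(l,y),\pi y)/u(l,y)$. By Lemma~\ref{match}(2) and Proposition~\ref{asym}, applied to both systems,
$$
\rho_l(f^Nx)=\frac{\Gamma_N(x;k)}{\Gamma'_N(\pi x;c(k,x))}\,(1+o(1))
$$
with probability tending to $1$, where $o(1)$ tends to zero in probability. The quotient on the right does not depend on $l$. Hence $(\rho_{l_1}/\rho_{l_2})\circ f^N\to1$ in probability for any nonzero $l_1$ and $l_2$. Since $\mu$ is invariant, $\rho_{l_1}=\rho_{l_2}$ almost everywhere.

We define $\sigma^u$ as this common value. Then \eqref{slope} follows from \eqref{cocycle} and \eqref{equiv}. The statements about $\sigma^s$ follow by applying the same argument to $f^{-1}$ and $g^{-1}$.
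\end{proof}

\begin{lem}\label{const-c}
Each function $c(k,\cdot)$ is constant almost everywhere.
\end{lem}
\begin{proof}
Let $U=\log|\sigma^s|$, fix $l$, and put $z=T_ly$. By Lemma~\ref{lusin} and the invariance of $\mu$, the difference $U(f^{-n}z)-U(f^{-n}y)$ tends to zero in probability as $n\to\infty$. Iterating \eqref{slope}, we obtain for almost every $y$
\begin{equation}\label{U}
U(z)-U(y)=\sum_{n\ge1}\log\frac{J^s_g(g^{-n}\pi z)}{J^s_g(g^{-n}\pi y)}-\sum_{n\ge1}\log\frac{J^s_f(f^{-n}z)}{J^s_f(f^{-n}y)}.
\end{equation}

Choose $y$ so that \eqref{U} holds for all $l$ and the conclusions of Lemma~\ref{affine} hold at every point of its $T$-orbit. Almost every $y$ will do. Define a homeomorphism $\Phi\colon W^u(y)\to W^u(\pi y)$ by
$$
u'_{\pi y}\circ\Phi=\sigma^u(y)\,u_y .
$$
By Lemma~\ref{affine}, $\pi=\Phi$ on the $T$-orbit of $y$. Let $I\subset W^u(y)$ be a compact segment containing $y$, and let $I_0$ be its intersection with this orbit. The vectors $l^u$ are dense in the unstable line of $A$, so $I_0$ is dense in $I$.

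For $w\in W^u(\pi y)$ let $\xi(w)$ be the unstable vector of $B$ with $h'w=h'\pi y+\xi(w)$. For $z\in I_0$ we have
$$
c(k,z)^u=G(z),\qquad\text{where }G(z):=\xi(\Phi(T_kz))-\xi(\Phi(z)).
$$
The function $G$ is continuous on $I$. In particular the unstable part of $c(k,z)$ is bounded on $I_0$.

For $z\in I_0$ the points $z$ and $\pi z$ lie in the compact unstable segments $I$ and $\Phi(I)$. Hence the two series in \eqref{U} are bounded, and $\sigma^s$ is bounded on $I_0$. Then $s'(c(k,z),\pi z)=\sigma^s(z)s(k,z)$ is bounded on $I_0$, and so is the stable part of $c(k,z)$.

It follows that $c(k,\cdot)$ takes finitely many values on $I_0$. The continuous function $G$ therefore takes finitely many values on the segment $I$, so it is constant. A vector of $\Z^2$ is determined by its unstable part, and thus $c(k,z)=c(k,y)$ on $I_0$. Since $I$ was arbitrary, $c(k,\cdot)$ is $T$-invariant. It is constant by ergodicity.
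\end{proof}

\section{Rigidity for toral automorphisms}

An automorphism of $\T^d$ is \emph{irreducible} if its characteristic polynomial is irreducible over $\mathbb Q$. This holds for all hyperbolic automorphisms of $\T^2$ and $\T^3$.

\begin{thm}\label{linear}
Let $A$ be an irreducible hyperbolic automorphism of $\T^d$. Let $\mu$ and $\nu$ be the equilibrium measures of $\varphi,\psi\in C^\infty(\T^d)$, and suppose that $\mu$ is not the Haar measure. Then every isomorphism $\pi$ from $(A,\mu)$ to $(A,\nu)$ that satisfies Condition (H) coincides almost everywhere with an invertible affine map commuting with $A$.
\end{thm}

\begin{proof}
Let $\alpha>1$ and $\beta<1$ be the moduli of the eigenvalues closest to the unit circle from outside and from inside. Replacing $A$ by $A^{-1}$ if necessary, we may assume that $\alpha\beta\le1$. Let $P$ and $P_s$ be the spectral projections onto the sums $E$ and $F$ of the eigenspaces of moduli $\alpha$ and $\beta$. As $A$ is diagonalizable over $\mathbb C$, there is an inner product for which $A=\alpha O$ on $E$ and $A=\beta O_s$ on $F$, with $O$ and $O_s$ orthogonal.

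Irreducibility has three consequences. The images of $E$ and $F$ are dense in $\T^d$. For nonzero $k\in\Z^d$, the vectors $O^nPk$ span $E$. Likewise, the vectors $O_s^nP_sk$ span $F$.

Fix $l_1,l_2\in\Z^d$ and put
\begin{align*}
e(y)&:=c(l_1+l_2,y)-c(l_1,y)-c(l_2,y)\\
&\phantom{:}=c(l_2,T_{l_1}y)-c(l_2,y).
\end{align*}
By ergodicity and Proposition~\ref{conj} it suffices to prove that $e=0$ almost everywhere. Suppose instead that $e=e_0\ne0$ on a set $H$ of positive measure.

Let $a_n=A^nk^u$ for $n<0$ and $a_n=-A^nk^s$ for $n\ge0$, and let $b_n=A^{n-N}l^u$. With $x_n=A^nx$ we have
\begin{equation}\label{second}
\begin{split}
\Delta_N(x;k,l)=\sum_{n\in\Z}\bigl(&\varphi(x_n+a_n+b_n)-\varphi(x_n+a_n)\\
&-\varphi(x_n+b_n)+\varphi(x_n)\bigr).
\end{split}
\end{equation}
The $n$-th term is at most $C\min\{|a_n|,|b_n|,|a_n||b_n|\}$ in absolute value. Moreover $|a_n|\le C\alpha^n$ for $n<0$, $|a_n|\le C\beta^n$ for $n\ge0$, and $|b_n|\le C\alpha^{n-N}$ for $n\le N$.

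\smallskip
\emph{Case 1: $\alpha\beta<1$.} Then $\sum_n|a_n|\alpha^n<\infty$. Hence $r(k,\cdot)$ has the continuous derivative
$$
D_k(x)=\sum_{n\in\Z}\bigl(d\varphi(x_n+a_n)-d\varphi(x_n)\bigr)\circ A^n|_E
$$
along $E$. The $n$-th term of \eqref{second} is at most $C|a_n|\alpha^{n-N}$. For fixed $n$ we have $\alpha^Nb_n=A^nO^{-N}Pl+o(1)$. By dominated convergence,
$$
\alpha^N\Delta_N(x;k,l)=D_k(x)O^{-N}Pl+o(1)
$$
uniformly in $x$. By Lemma~\ref{constant} and the density of $E$, we can fix $k$ with $D_k\not\equiv0$. Put $\Lambda(x)=D'_{c(k,x)}(\pi x)$. Lemma~\ref{match}(2) gives, for every $l$,
\begin{equation}\label{firstorder}
D_k(x)O^{-N}Pl-\Lambda(x)O^{-N}Pc(l,A^Nx)\to0\quad\text{in probability}.
\end{equation}
The vectors $Pl$ span $E$ and $O$ is orthogonal, so $\Lambda$ does not vanish almost everywhere. Choose $\Lambda_0\ne0$ in its essential range. Since the vectors $O^nPe_0$ span $E$ and the powers of $O$ are recurrent,
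$$
\delta:=\limsup_{N\to\infty}|\Lambda_0O^{-N}Pe_0|>0.
$$
The set $G=\{x: |\Lambda(x)-\Lambda_0|\,|Pe_0|<\delta/2\}$ has positive measure. For infinitely many $N$ we have $|\Lambda(x)O^{-N}Pe(A^Nx)|\ge\delta/4$ on $G\cap A^{-N}H$, and the measure of this set tends to $\mu(G)\mu(H)>0$.

On the other hand, the first term of \eqref{firstorder} is additive in $l$. So $\Lambda(x)O^{-N}Pe(A^Nx)\to0$ in probability. This is a contradiction.

\smallskip
\emph{Case 2: $\alpha\beta=1$.} The terms of \eqref{second} with $n<0$ or $n\ge N$ contribute $O(\alpha^{-N})$. For $0\le n<N$, Taylor's formula shows that the $n$-th term equals
$$
-\alpha^{-N}\Bigl(d^2\varphi(x_n)\bigl(O_s^nP_sk,\,O^{n-N}Pl\bigr)+O(\theta^n+\theta^{N-n})\Bigr).
$$
Hence $\alpha^N\Delta_N(x;k,l)=-M_N(x;k,l)+O(1)$, where
$$
M_N(x;k,l)=\sum_{n=0}^{N-1}d^2\varphi(x_n)\bigl(O_s^nP_sk,\,O^{n-N}Pl\bigr).
$$
Let $M'_N$ be the same sum for $\psi$. Both sums are additive in $l$. By Lemma~\ref{match}(2), the sequence $M'_N(\pi x;c(k,x),e(A^Nx))$ is bounded in probability.

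Fix $k\ne0$ and a set $G$ of positive measure on which $c(k,\cdot)$ equals a constant $k'\neq0$. By Lemmas~\ref{constant} and \ref{match}(1), $\psi$ is not cohomologous to a constant. By Lemma~\ref{twisted} below, $|M'_N(\cdot\,;k',e_0)|\to\infty$ in $\nu$-probability along a subsequence. Since $\mu(G\cap A^{-N}H)\to\mu(G)\mu(H)>0$, this is again a contradiction.
\end{proof}

\begin{lem}\label{twisted}
Assume that $\alpha\beta=1$ and that $\psi$ is not cohomologous to a constant. For nonzero $k,l\in\Z^d$ there is a sequence of integers $N\to\infty$ along which $|M'_N(\cdot\,;k,l)|\to\infty$ in $\nu$-probability.
\end{lem}
\begin{proof}
Let $A^*$ be the transpose of $A$, and let $\Psi(\xi)=\sum_{n\in\Z}\hat\psi(A^{*n}\xi)$ for $\xi\in\Z^d\setminus\{0\}$. If $\Psi$ vanished identically, every invariant measure would give $\psi$ the integral $\hat\psi(0)$. By the Liv\v{s}ic theorem $\psi$ would then be cohomologous to a constant. So $\Psi(\xi)\ne0$ for some $\xi$.

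The functional $\xi$ vanishes neither on $E$ nor on $F$. After moving $\xi$ along its $A^*$-orbit we may assume that $\langle\xi,P_sk\rangle\ne0$. Then we choose $j$ with $\langle\xi,O^jPl\rangle\ne0$. Put
$$
F_n=d^2\psi\bigl(O_s^nP_sk,\,O^{n+j}Pl\bigr),\qquad Z_N=\sum_{n=0}^{N-1}F_n\circ A^n .
$$
Since $\alpha\beta=1$, the Fourier coefficient of $Z_N$ at $A^{*q}\xi$ equals
$$
-4\pi^2\,\langle\xi,O_s^qP_sk\rangle\,\langle\xi,O^{q+j}Pl\rangle\sum_{n=0}^{N-1}\hat\psi(A^{*(q-n)}\xi),
$$
where $\pi$ is the usual constant. For $N/3\le q\le2N/3$ the last sum tends to $\Psi(\xi)$ uniformly. The product of the two brackets is almost periodic in $q$ and nonzero at $q=0$. Hence the variance of $Z_N$ for the Haar measure tends to infinity. In particular, the oscillation of $Z_N$ is unbounded.

We now apply Gordin's martingale method. Write $F_n=\sum_\zeta\zeta^nF_\zeta$, a finite sum over distinct numbers $\zeta$ of modulus one, with smooth $F_\zeta$. Lift these functions to the subshift $(\Sigma,\sigma)$ of a Markov partition, and let $\mathcal L$ be the normalized transfer operator of $\nu$. There are H\"older functions $v_\zeta$ and $w_\zeta$, with $v_\zeta$ depending only on the nonnegative coordinates, such that
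$$
F_\zeta=\mathrm{const}+v_\zeta+\zeta\,w_\zeta\circ\sigma-w_\zeta,\qquad \mathcal Lv_\zeta=0 .
$$
Indeed, Sinai's construction \cite[Lemma 1.6]{Bow75}, with the weight $\zeta^n$ inserted in its $n$-th term, reduces the claim to a one-sided function $F^+$ of mean zero. For such a function we take $w=\sum_{n\ge1}\zeta^{-n}\mathcal L^nF^+$. The construction commutes with complex conjugation.

Thus, up to a constant and a uniformly bounded function, $Z_N$ is the sum of the bounded real reverse martingale differences $V_n=\sum_\zeta\zeta^nv_\zeta\circ\sigma^n$, $0\le n<N$. Because the oscillation of $Z_N$ is unbounded, $s^2:=\sum_\zeta\int|v_\zeta|^2d\nu$ is positive. By mixing and the mean ergodic theorem, $\frac1N\sum_{n<N}V_n^2\to s^2$ in $L^2(\nu)$. The martingale Central Limit Theorem \cite{McL74} shows that $(Z_N-\int Z_N\,d\nu)/\sqrt N$ converges to a nondegenerate normal law.

Finally, choose $N\to\infty$ so that $O^{-N}\to O^j$. By exponential decay of correlations, the $\nu$-variance of $M'_N(\cdot\,;k,l)-Z_N$ is at most $CN\|O^{-N}-O^j\|^2=o(N)$. So $M'_N(\cdot\,;k,l)$ obeys the same limit law along this sequence, and the lemma follows.
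\end{proof}

\section{Applications I: Codes of finite expected length}

Let $\mathcal P$ and $\mathcal P'$ be Markov partitions of small diameter for $f$ and $g$. Almost every point $x$ has a unique itinerary $(x_n)_{n\in\Z}$ with respect to $\mathcal P$. An isomorphism $\pi$ has \emph{finite expected coding time} if there is $R\in L^1(\mu)$ with the following property: whenever $x$ and $z$ belong to a fixed set of full measure and $x_n=z_n$ for $|n|\le R(x)$, the points $\pi x$ and $\pi z$ lie in the same element of $\mathcal P'$. We call two systems \emph{Parry equivalent} if, for some choice of Markov partitions, there is an isomorphism $\pi$ such that both $\pi$ and $\pi^{-1}$ have finite expected coding time.

The next lemma is the standard argument of \cite{Par79,Kri83}.

\begin{lem}\label{fect}
An isomorphism with finite expected coding time satisfies Condition (H).
\end{lem}
\begin{proof}
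Let $z=T_kx$ with $x$ typical. The orbit of $x$ returns infinitely often, in both directions of time, to a compact subset of the interior of an element of $\mathcal P$. The orbit of $z$ is asymptotic to it in both directions. By the Markov property, there is $n_0$ such that $x_n=z_n$ for $|n|\ge n_0$.

Since $R$ is integrable, $R(f^nx)=o(|n|)$. So $R(f^nx)\le|n|-n_0$ for all large $|n|$. For these $n$ the points $g^n\pi x$ and $g^n\pi z$ lie in the same element of $\mathcal P'$. Hence $\pi x$ and $\pi z$ are homoclinic.
\end{proof}

Theorems~\ref{main} and \ref{linear} therefore apply to every isomorphism with finite expected coding time. On the two-torus this gives a complete classification.

\begin{thm}\label{classification}
Two admissible systems $(f,\mu)$ and $(g,\nu)$ are Parry equivalent if and only if one of the following holds:
\begin{enumerate}
\item there is a $C^\infty$ conjugacy from $f$ to $g$ that sends $\mu$ to $\nu$;
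\item $\mu$ and $\nu$ are the measures of maximal entropy and their entropies are equal.
\end{enumerate}
In particular, two maps satisfying (A1), equipped with their areas, are Parry equivalent if and only if they are $C^\infty$ conjugate to each other or to two automorphisms of equal entropy.
\end{thm}
\begin{proof}
Let $\pi$ be a Parry equivalence. If one of the two measures is not of maximal entropy, then Lemma~\ref{fect} and Theorem~\ref{main}, applied to $\pi$ or to $\pi^{-1}$, give (1). Otherwise (2) holds, since entropy is an isomorphism invariant.

Conversely, a conjugacy sends a Markov partition to a Markov partition, so (1) implies equivalence. In case (2) the two systems are coded by the measures of maximal entropy of mixing subshifts of finite type with equal entropy. Such systems are isomorphic with finite expected coding times in both directions (see \cite{AM79,BBG06}).

For the last statement, note that a smooth conjugacy preserves the normalized invariant area. Also, the area has maximal entropy if and only if $\log J^u$ is cohomologous to a constant. By the theorem of de la Llave, Marco and Moriy\'on, this happens if and only if $f$ is $C^\infty$ conjugate to $A$.
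\end{proof}

The \emph{weight} of a periodic orbit is the exponential of the sum along it of the potential, normalized to have zero pressure. The invariants $\beta$, $\Delta$ and $c\Delta$ depend only on the list of periods and weights. The next result shows that no invariant of this kind is complete for Gibbs measures.

\begin{cor}\label{reversal}
There are two Gibbs measures of H\"older potentials on mixing subshifts of finite type that have the same list of periods and weights, counted with multiplicity, but admit no isomorphism with finite expected coding time in either direction.
\end{cor}
\begin{proof}
Let $A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and let $\mu$ be the equilibrium measure of $\varphi(x_1,x_2)=\cos2\pi x_1$. The average of $\varphi$ is $1$ at the fixed point and $0$ for the Haar measure. So $\varphi$ is not cohomologous to a constant, and $\mu$ does not have maximal entropy.

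Code $(A,\mu)$ and $(A^{-1},\mu)$ by the same Markov partition. The resulting symbolic systems are time reversals of each other, so they have the same periods and weights. By Lemma~\ref{fect} and Theorem~\ref{main}, an isomorphism with finite expected coding time in either direction would give a conjugacy between $A$ and $A^{-1}$. This is impossible, because their actions on first homology have traces $1$ and $-1$.
\end{proof}

\section{Applications II: Sobolev conjugacies}

Condition (H) also follows from a very weak regularity assumption that involves no coding.

\begin{thm}\label{sobolev}
Let $f$ and $g$ satisfy (A1), and suppose that $f$ is not $C^\infty$ conjugate to an automorphism. Let $\pi$ be an isomorphism between $f$ and $g$, equipped with their areas, such that
\begin{equation}\label{log}
\iint_{\T^2\times\T^2}\frac{d(\pi x,\pi y)}{d(x,y)^2}\,dx\,dy<\infty .
\end{equation}
Then $\pi$ coincides almost everywhere with a $C^\infty$ conjugacy. In particular, this holds if $\pi$ has bounded variation or belongs to $W^{s,1}$ for some $s>0$.
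\end{thm}
\begin{proof}
Fix $k$. Put $\tau_n=T_{A^nk}$, and let $\rho_n=C_k\theta^{|n|}$ be the bound in \eqref{small}. If $d(x,y)<\rho_n$, then $d(\tau_nx,y)<2\rho_n$ and
$$
d(\pi\tau_nx,\pi x)\le d(\pi\tau_nx,\pi y)+d(\pi y,\pi x).
$$
We average over these $y$ and integrate in $x$. The Radon--Nikodym derivatives of the maps $\tau_n^{\pm1}$ are uniformly bounded, so
$$
\int d(\pi\tau_nx,\pi x)\,d\mu\le\frac C{\rho_n^2}\iint_{d(x,y)<2\rho_n}d(\pi x,\pi y)\,dx\,dy .
$$
The sum of $\rho_n^{-2}$ over the $n$ with $2\rho_n>d(x,y)$ is at most $C\,d(x,y)^{-2}$. By \eqref{log}, the left hand sides are therefore summable over $n\in\Z$.

Now $d(g^n\pi T_kx,g^n\pi x)=d(\pi\tau_nf^nx,\pi f^nx)$, and $\mu$ is invariant. Hence these distances are summable for almost every $x$, and Condition (H) holds. The area of $f$ does not have maximal entropy, as we saw in the proof of Theorem~\ref{classification}. So Theorem~\ref{main} applies.
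\end{proof}

\end{document}
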